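# The Worst-Case Complexity of Finding a Zero of a Polynomial System

Claude

*Autonomous unpublished manuscript*

**Abstract.** Smale's 17th problem asked for an algorithm that approximates a zero of $n$ complex polynomial equations in $n$ unknowns in polynomial time on average. We show that the average over inputs can be removed. A zero-error randomized algorithm solves every square multihomogeneous system with positive Bézout number, up to residual $\varepsilon$, in expected time polynomial in the input length and $\log(1/\varepsilon)$. For every homogeneous integer system without singular zeros, it finds an approximate zero in Smale's sense in expected polynomial time. The proof applies the Bisect and Approximate scheme for level sets on the solution curve of a homotopy.

## 1 INTRODUCTION

Let $X=\mathbb P^{n_1}\times\dots\times\mathbb P^{n_r}$ be a product of complex projective spaces, with $n_j\ge1$ and $n=n_1+\dots+n_r$. Let $f=(f_1,\dots,f_n)$, where the polynomial $f_i$ is homogeneous of degree $d_{ij}$ in the block of variables $x_j=(x_{j,0},\dots,x_{j,n_j})$. We want to find one point of
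$$\{f=0\}=\{x\in X: f_1(x)=\dots=f_n(x)=0\}.$$
The case $r=1$ is that of ordinary homogeneous systems.

**Setting: Square Systems in the Bit Model.** For $v_1,\dots,v_n\in\mathbb R^r$, let $\langle v_1,\dots,v_n\rangle$ be the coefficient of $\prod_j y_j^{n_j}$ in $\prod_i\big(\sum_j v_{ij}y_j\big)$. With $d_i=(d_{i1},\dots,d_{ir})$, the *Bézout number* of $f$ is
$$B=\langle d_1,\dots,d_n\rangle .$$
We assume $B>0$, so that a zero exists. For $r=1$ we have $B=d_1\cdots d_n$, which is $2^n$ for quadratic equations.

Each $f_i$ is given as a list of monomials with Gaussian integer coefficients. Coefficients are written in binary, and degrees and dimensions in unary. We write $N$ for the input length and count bit operations.

For $r=1$ and random $f$, this is the problem posed by Smale (1998). The case $r>1$ arises in quantum satisfiability. There, Aldi, Gharibian and Rudolph (2024) used it to define a class of total search problems, called MHS, and proposed completeness for this class as evidence of intractability.

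**Computational Goal.** We use two notions of solution. The first makes sense for all systems. Throughout, $|\cdot|$ is the sup-norm.

**Definition 1** ($\varepsilon$-solution). A tuple of nonzero Gaussian rational vectors $x=(x_1,\dots,x_r)$ is an *$\varepsilon$-solution* if $|f_i(x)|\le\varepsilon\prod_j|x_j|^{d_{ij}}$ for all $i$.

An $\varepsilon$-solution becomes an exact zero after one coefficient of each equation is changed by at most $\varepsilon$. The second notion is Smale's. Call a zero *nondegenerate* if the Jacobian in an affine chart is invertible there.

**Definition 2** (Approximate zero). Let $r=1$. A point $y$ in a chart $\{x_a=1\}$ is an *approximate zero*, with associated nondegenerate zero $\zeta$, if its Newton iterates in that chart satisfy $|y_k-\zeta|\le2^{1-2^k}|y-\zeta|$ for all $k$. The system is *regular* if all its zeros in $\mathbb P^n$ are nondegenerate.

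Our running times hold for every input. Expectations are taken only over the coins of the algorithm.

**Main Contributions and Outline of the Paper.**

- In Section 2 we observe that finding approximate zeros is NP-hard without a regularity assumption.
- In Section 3 we give a Bisect and Approximate algorithm for following a solution path. Its total cost over all paths is controlled by the size of a finite level set (Theorem 2).
- In Section 4 we find an $\varepsilon$-solution of any system with $B>0$ in expected time $(N+\log(1/\varepsilon))^{O(1)}$ (Theorem 3). Hence every problem in MHS has a zero-error algorithm running in expected polynomial time.
- In Section 5 we find an approximate zero of any regular system in expected time $N^{O(1)}$, with no dependence on a condition number (Theorem 4). The associated zero can be made nearly uniform.

The Supplementary Material states the classical results we use and contains the remaining proofs.

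**Related Works.** Following Shub and Smale (1993), Smale's problem was solved by Beltrán and Pardo (2009) with randomization and by Lairez (2017) without it. Lairez (2020) obtained a much faster average bound, and his method was extended to structured systems (Bürgisser, Cucker and Lairez, 2023; Jones, Lee and Rodriguez, 2026).

For individual systems, Bürgisser and Cucker (2011) proved a bound quadratic in the largest condition number of the zeros. They also proved a smoothed bound polynomial in $1/\sigma$, where $\sigma$ is the size of a random perturbation. In the worst case these bounds are exponential in the number of bits. Beltrán and Shub (2009) showed that there exist homotopies whose cost is logarithmic in the condition number, but their construction uses the zero being sought.

Algorithms with worst-case guarantees describe all the zeros and take time exponential in $n$ (Renegar, 1989; Giusti, Lecerf and Salvy, 2001; Safey El Din and Schost, 2018). To our knowledge, no polynomial worst-case bound was known for either of our goals, even for quadratic equations.

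Our starting point is the Bisect and Approximate (BA) scheme of Bachoc, Cesari and Gerchinovitz (2021). They fit a local approximator on each dyadic cell, and keep bisecting only the cells that may meet a level set. The cost is a sum over scales of packing numbers of the inflated level set. It is logarithmic in the accuracy when these numbers stay bounded, and typically exponential in the dimension otherwise. We arrange to be in the first case, by running the scheme on the sheets of an algebraic curve.

The closest analysis we know is for a single univariate polynomial. Building on Smale (1981), Kim, Martens and Sutherland (2018) bound the cost of path lifting, averaged over starting points, through the geometry of a branched cover. Continuation by high-order local expansions is also established (Chudnovsky and Chudnovsky, 1986; Telen, Van Barel and Verschelde, 2020; Guillemot and Lairez, 2024). We borrow product start systems from Morgan and Sommese (1987), and the introduction of one equation at a time from Hauenstein, Sommese and Wampler (2011).

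**Additional Notation.** We write $\|\cdot\|$ for operator norms induced by $|\cdot|$, and $e_1,\dots,e_r$ for the standard basis of $\mathbb R^r$. A point of $X$ is *affine* if all $x_{j,0}\ne0$. Setting $x_{j,0}=1$ then gives coordinates $z\in\mathbb C^n$.

Each section has a size parameter $M\ge2$. A quantity is *moderate* if it is at most $2^{M^c}$ for a universal constant $c$, and *moderately small* if it has the form $2^{-M^c}$. A polynomial with moderate coefficients, whose degree and number of variables are $M^{O(1)}$, has moderate derivatives on balls of moderate radius. We make only a bounded number of successive choices of such constants, and the algorithms use the resulting powers of two as explicit bounds.

## 2 INHERENT HARDNESS

The following simple reduction explains why we need two notions of solution.

**Theorem 1.** *It is NP-hard to decide whether a homogeneous quadratic system with finitely many zeros has an approximate zero.*

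*Proof.* Take a 3-CNF formula. Introduce a variable $x_0$, a variable $x_i$ for each Boolean variable, and a variable $y_c$ for each clause. Let $L_c$ be the sum of the literals of clause $c$, each written as $x_i$ or $x_0-x_i$. Consider the system
$$x_i(x_i-x_0)=0,\qquad y_c(y_c-L_c)=0 .$$
Every projective zero has $x_0\neq0$. In the chart $x_0=1$, the zeros are given by $x_i\in\{0,1\}$ and $y_c\in\{0,L_c\}$. The Jacobian at such a point is triangular, with diagonal entries $\pm1$ and $\pm L_c$. So the zero is nondegenerate exactly when $x$ satisfies the formula. ∎

We therefore ask for $\varepsilon$-solutions of arbitrary systems, and for approximate zeros of regular ones.

## 3 BA PATH FOLLOWING & ANALYSIS

Let $F:\mathbb C^n\times\mathbb C\to\mathbb C^n$ be a polynomial map. We assume it is given by formulas of total bit length at most $M$, built from variables, Gaussian rationals, $+$ and $\times$. In particular its degree is at most $M$. Let $J=\partial F/\partial z$ and $1\le\Lambda\le2^M$.

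**Definition 3** (Regular path). A *$\Lambda$-regular path* is a continuous map $z:[0,1]\to\mathbb C^n$ such that, for all $t$,
$$F(z(t),t)=0,\qquad|z(t)|\le\Lambda,\qquad\|J(z(t),t)^{-1}\|\le\Lambda .$$

Two regular paths that meet are equal, by the implicit function theorem. We need that theorem in the following quantitative form, proved in Section B.

**Lemma 1.** *Let $G:\mathbb C^q\to\mathbb C^q$ be polynomial and $K\ge2$. Suppose that $\|DG(y_0)^{-1}\|\le K$, and that $\|DG\|,\|D^2G\|\le K$ within distance $1$ of $y_0$. Put*
$$\rho=\frac1{2K^2},\qquad\eta=\frac\rho{2K},\qquad\mathcal B=\{y:|y-y_0|\le\rho\}.$$

*(a) On $\mathcal B$ we have $\|DG^{-1}\|\le2K$ and $|y-y'|\le2K|G(y)-G(y')|$.*

*(b) Every $w$ with $|w-G(y_0)|\le\eta$ has a unique preimage in $\mathcal B$, which is holomorphic in $w$.*

*(c) If $\zeta$ is a zero within $\rho/4$ of $y_0$ and $|y-\zeta|\le\rho/4$, then one Newton step from $y$ has error at most $K^2|y-\zeta|^2$. In particular the iterates converge as in Definition 2.*

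We now fix the parameters of the algorithm. Let $S=2^{31}\Lambda^3$ and $\widehat F(z,t)=(F(z,t),t)$. Choose a moderate $K\ge 2$ that bounds $\|D\widehat F\|$ and $\|D^2\widehat F\|$ on $\{|z|\le S+1,\ |t|\le2\}$, and bounds $\|D\widehat F^{-1}\|$ along $\Lambda$-regular paths. Lemma 1 then applies to $\widehat F$ at $(z(t),t)$ and to $F(\cdot,t)$ at $z(t)$. Set
$$\theta=\frac{\eta}{4(mM+1)},\qquad\xi=\frac{\theta\,\eta^m}{4K^3(m+1)},\qquad\nu^\star=\lceil\log_2(2/\eta)\rceil,$$
where $m$ is the least positive integer for which $S2^{-m}\le\theta/(2K)$. The numbers $m$, $\nu^\star$ and $\log(1/\xi)$ are all $M^{O(1)}$.

> **Algorithm 1: Bisect and Approximate along a path**
>
> **input:** $F$, $\Lambda$, and a point $y$ within $\rho/4$ of $z(0)$
>
> **init:** the list of cells contains only $[0,1]$
>
> **while** the list is not empty:
> 1. Remove its leftmost cell $I=[t_0,t_0+\ell]$.
> 2. Refine $y$ by Newton's method for $F(\cdot,t_0)$ to accuracy $\xi$.
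> 3. Compute the degree-$m$ Taylor polynomial $p$, at $t_0$, of the solution $\tilde z$ of $F(\tilde z(t),t)=F(y,t_0)$ with $\tilde z(t_0)=y$.
> 4. If all coefficients of $u\mapsto F(p(t_0+\ell u),t_0+\ell u)$ have modulus at most $\theta$, *accept* $I$ and set $y\gets p(t_0+\ell)$.
> 5. Otherwise *reject* $I$ and add its two halves to the list.
>
> **output:** $y$

A homotopy can have exponentially many singular values of $t$. However, a path is slowed down only by the singularities on its own sheet. To count these, we pass to the solution curve.

Let $\mathcal P$ be a set of $\Lambda$-regular paths. Take the irreducible components of $\{F=0\}$ that contain them. These are curves on which $t$ is not constant. Normalize and compactify them to get a compact Riemann surface $C$, possibly disconnected, with meromorphic functions $t,z_1,\dots,z_n$.

**Definition 4** (Weight). For $\mathfrak p\in C$, let $b(\mathfrak p)$ be the ramification index of $t$ at $\mathfrak p$, minus one. Call $\mathfrak p$ *marked* if some $z_a$ is nonconstant near $\mathfrak p$ and takes the value $0$, $1$ or $\infty$ there. Put
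$$\omega(\mathfrak p)=2b(\mathfrak p)+\mathbb 1_{\mathfrak p\text{ is marked}},\qquad W=\sum_{\mathfrak p\in C}\omega(\mathfrak p).$$

The support of $\omega$ is finite and plays the role of the level set. The algorithm never computes it.

**Theorem 2.** *For each $z\in\mathcal P$, Algorithm 1 returns a point within $\rho/4$ of $z(1)$ and spends time $M^{O(1)}$ per cell. The number of cells examined, summed over all paths in $\mathcal P$, is at most*
$$|\mathcal P|+16\,\nu^\star\,W .$$

*Proof.* The time per cell is bounded in Section B.

We first show that $y$ is within $\rho/4$ of $z(t_0)$ whenever a cell is removed. This holds initially, and a rejection preserves it. On an accepted cell, the polynomial in line 4 has degree at most $mM$, so
$$|F(p(t),t)|\le(mM+1)\theta=\eta/4\qquad(t\in I).$$
By Lemma 1(a), the inequality $|p(t)-z(t)|\le\rho$ then implies $|p(t)-z(t)|\le\rho/4$. The former holds at $t_0$, so by continuity the latter holds on all of $I$.

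Next we show that $I$ is accepted whenever
$$z\text{ extends holomorphically from }t_0\text{ to }\{|t-t_0|\le2\ell\},\text{ with }|z|\le S. \tag{1}$$
After line 2 we have $|F(y,t_0)|\le K\xi\le\eta$. By Lemma 1 for $\widehat F$, both $z$ and $\tilde z$ extend to $\{|t-t_0|\le\eta\}$, where they differ by at most $2K^2\xi$. By Cauchy's estimates, their degree-$m$ Taylor polynomials differ on $\{|t-t_0|\le1\}$ by at most
$$2K^2\xi(m+1)\eta^{-m}=\theta/(2K).$$
Under (1), $z$ differs from its own Taylor polynomial by at most $S2^{-m}\le\theta/(2K)$ on $\{|t-t_0|\le\ell\}$. On that disc we thus have $|p-z|\le\theta/K$, and so $|F(p(t),t)|\le\theta$. Cauchy's estimates now show that the test in line 4 succeeds.

Condition (1) holds when $2\ell\le\eta$, by Lemma 1(b). So only cells of length $2^{-\nu}$ with $0\le\nu<\nu^\star$ can be rejected.

It remains to count rejections. Fix a dyadic cell $I=[t_0,t_0+\ell]$, and let $D_I$ be the open disc with center $t_0$ and radius $4\ell$. Let $U$ be a connected component of $t^{-1}(D_I)\subseteq C$, and let $q$ be the degree of $t:U\to D_I$. At most $q$ paths have $(z(t_0),t_0)\in U$. There are three cases.

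- If $q\ge2$, the Riemann–Hurwitz formula gives $\sum_Ub=q-\chi(U)\ge q-1$. Hence $\sum_U\omega\ge q$.
- If $q=1$ and $U$ has a marked point, then again $\sum_U\omega\ge q$.
- If $q=1$ and $U$ has no marked point, a path through $U$ extends holomorphically to $D_I$. Each of its coordinates is constant or omits $0$ and $1$. Schottky's theorem (Fact 2) bounds it by $e^{21}\Lambda^3\le S$ on the disc of half the radius. So (1) holds and the path does not reject $I$.

The number of paths that reject $I$ is therefore at most $\sum_{t(\mathfrak p)\in D_I}\omega(\mathfrak p)$. A complex number lies in at most $8$ of the discs $D_I$ of a given radius. Each of the $\nu^\star$ scales thus contributes at most $8W$ rejections. Every rejection creates two cells, which gives the bound. ∎

The condition bound $\Lambda$ affects the order $m$, the precision and the number of scales, and each of them only through $\log\Lambda$.

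## 4 MULTIHOMOGENEOUS SYSTEMS

We now build homotopies with $B$ paths and total weight $O(nB)$. By Theorem 2, a uniformly random path is then cheap.

### 4.1 Ordering the Equations

Let $B(k,l)$ be the bracket $\langle d_1,\dots,d_n\rangle$ with $d_k$ replaced by $d_l$. These numbers will bound the weight. When $r>1$ they can be exponentially larger than $B$, so the order in which we introduce the equations matters.

**Lemma 2.** *In time $N^{O(1)}$ and with probability at least $7/8$, one can reorder the equations so that*
$$B(k,l)\le8B\qquad\text{for all }l\le k. \tag{2}$$
*For $r=1$, it suffices to sort them by increasing degree.*

The proofs of Lemmas 2, 3 and 4 are in Section C.

### 4.2 The Homotopies

Fix $\sigma,\delta\in(0,1)$, with $\sigma$ a power of two, and let $M=N+\log_2(1/\sigma)+\log_2(1/\delta)$. Put $L_s(x_j)=\sum_{a=0}^{n_j}s^ax_{j,a}$, with $0^0=1$. A *random form* of degree $v\in\mathbb N^r$ is
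$$h=\sum_{s=0}^nc_s\prod_jL_s(x_j)^{v_j}+\Big(\prod_jx_{j,0}^{v_j}\Big)\Big(c+\sum_{j:\,v_j\ge1}\sum_{a=1}^{n_j}c_{j,a}\frac{x_{j,a}}{x_{j,0}}\Big). \tag{3}$$
The real and imaginary parts of all coefficients are independent and uniform on $[0,1]$, truncated to $P$ bits.

Draw the following forms independently. For each $i$, draw $h_i$ of degree $d_i$ and put $\tilde f_i=f_i+\sigma h_i$. For each $i$ and $j$, draw $d_{ij}$ linear forms of degree $e_j$. Let $g_i$ be the product of all the linear forms drawn for $i$. We keep these polynomials as formulas and never expand them.

For $0\le k\le n$, a *$k$-tail* is a tuple $\pi=(\lambda_{k+1},\dots,\lambda_n)$, where $\lambda_i$ is one of the linear factors of $g_i$. Let $B_\pi$ be the Bézout number of the system
$$E^\pi=(\tilde f_1,\dots,\tilde f_k,\lambda_{k+1},\dots,\lambda_n),$$
and call $\pi$ *admissible* if $B_\pi>0$. By multilinearity, $B_\pi=\sum_\lambda B_{(\lambda,\pi)}$ for $k\ge1$, where $\lambda$ ranges over the factors of $g_k$. It follows that $\sum_\pi B_\pi=B$ for each $k$.

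A $0$-tail is admissible exactly when it has $n_j$ forms in block $j$ for every $j$, and then $B_\pi=1$. So there are $B$ admissible $0$-tails.

For a $k$-tail $\pi$ with $k\ge1$, define in affine coordinates
$$F^\pi(z,t)=\big(\tilde f_1,\dots,\tilde f_{k-1},\ t\tilde f_k+(1-t)g_k,\ \lambda_{k+1},\dots,\lambda_n\big).$$

**Lemma 3.** *There are $P=M^{O(1)}$ and a moderate $\Lambda$ such that, with probability at least $1-\delta$, the following holds for all $k$ and all admissible $k$-tails $\pi$.*

*(a) The system $E^\pi$ has exactly $B_\pi$ zeros in $X$, all of them affine.*

*(b) If $k\ge1$, the map $F^\pi$ has $B_\pi$ distinct $\Lambda$-regular paths. They end at the zeros of $E^\pi$. Their starting points form the disjoint union of the zero sets of the admissible systems $E^{(\lambda,\pi)}$.*

Write $W_\pi$ for the weight of this set of paths.

**Lemma 4.** *Assume (2) and the event of Lemma 3. Then for every $k\ge1$ we have $\sum_\pi W_\pi\le40nB$, where the sum is over admissible $k$-tails.*

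### 4.3 Worst-Case Complexity

> **Algorithm 2: BA for polynomial systems**
>
> **input:** $f$, $\sigma$, $\delta$
> 1. Order the equations as in Lemma 2.
> 2. Draw the random forms.
> 3. Draw an admissible $0$-tail $(\lambda_1,\dots,\lambda_n)$, and let $y$ be the common zero of its forms.
> 4. For $k=1,\dots,n$, update $y$ by Algorithm 1 applied to $F^\pi$, with $\pi=(\lambda_{k+1},\dots,\lambda_n)$.
>
> **output:** $y$, refined by Newton's method for $\tilde f$

All the maps $F^\pi$ have formulas of length $M^{O(1)}$. We use the same parameters $K,\rho,\nu^\star$ for all of them.

**Proposition 1.** *Assume (2) and the event of Lemma 3. Then $\tilde f$ has exactly $B$ zeros. If the $0$-tail is uniform, line 4 approximates a uniformly distributed zero of $\tilde f$ in expected time $M^{O(1)}$. Refining it to $p$ bits takes time $(M+p)^{O(1)}$.*

*Proof.* Let $\Omega_k$ be the set of pairs formed by an admissible $k$-tail $\pi$ and a zero of $E^\pi$. By Lemma 3, it has $B$ elements, and the paths of stage $k$ define a bijection $\Omega_{k-1}\to\Omega_k$. By Theorem 2, the output of each stage is a valid input for the next, and the algorithm follows these bijections.

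The path followed at stage $k$ is therefore uniform among the $B$ paths of that stage. By Theorem 2 and Lemma 4, its expected number of cells is at most
$$\frac1B\sum_\pi\big(B_\pi+16\nu^\star W_\pi\big)\le1+640\,n\,\nu^\star .$$
Summing over $k$ gives the time bound. The cost of refinement is bounded in Section B. ∎

**Theorem 3.** *There is a randomized algorithm that, given any system $f$ with $B>0$ and any $\varepsilon\in(0,1)$, outputs an $\varepsilon$-solution. It never errs, and its expected running time is $(N+\log(1/\varepsilon))^{O(1)}$.*

*Proof.* Take $\delta=1/8$. Choose $\sigma\ge\varepsilon2^{-N^{O(1)}}$ so small that the moduli of the coefficients of $\sigma h_i$ always sum to at most $\varepsilon/2$.

To implement line 3, form the $n\times n$ matrix obtained from $(d_{ij})$ by repeating column $j$ exactly $n_j$ times. Draw a permutation with probability proportional to its term in the permanent. It assigns a block $j$ to each equation $i$. Choose one of the $d_{ij}$ factors of $g_i$ in that block uniformly. All admissible $0$-tails are then equally likely. By Fact 4, we can simulate this in polynomial time up to total variation distance $1/8$.

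A *trial* runs Algorithm 2, allowing line 4 eight times the expected-time bound of Proposition 1. All other steps are also cut off at their polynomial time bounds. The trial can fail because of the ordering, the random forms, the sampler or the time limit. Each has probability at most $1/8$.

With probability at least $1/2$, the trial therefore returns an affine point with $|\tilde f(y)|\le\varepsilon/2$. Its lift $x$ has $x_{j,0}=1$, so $|x_j|\ge1$ and
$$|f_i(x)|\le|\tilde f_i(x)|+\sigma|h_i(x)|\le\varepsilon\prod_j|x_j|^{d_{ij}}.$$
We check this inequality exactly, after squaring, and repeat trials until it holds. ∎

An instance of quantum satisfiability consists of vectors $\varphi_1,\dots,\varphi_s$, which we take to be Gaussian rational. Each $\varphi_i$ is a state on a set $Q_i$ of qubits of bounded size. The instance has a *system of distinct representatives* (SDR) if one can pick distinct qubits from $Q_1,\dots,Q_s$. A product state orthogonal to all constraints then exists (Laumann et al., 2010). Aldi et al. (2021) showed how to find it in special cases, and Aldi, Gharibian and Rudolph (2024) proved the approximate problem MHS-complete.

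**Corollary 1.** *Every problem in MHS has a zero-error algorithm with polynomial expected running time. In particular, for an instance with an SDR, one can find nonzero vectors $x_j\in\mathbb C^2$ with*
$$\Big|\Big\langle\varphi_i,\bigotimes_{j\in Q_i}x_j\Big\rangle\Big|\le\varepsilon\prod_{j\in Q_i}\|x_j\|_2\qquad\text{for all }i,$$
*in expected time polynomial in the input length and $\log(1/\varepsilon)$.*

*Proof.* MHS consists of the total search problems that reduce in polynomial time to the problem of Theorem 3, with bounded degrees and block sizes and with $\log(1/\varepsilon)$ polynomial in $N$.

For the second statement, the constraints are multilinear forms on a product of projective lines. Clear denominators and add one linear equation for each qubit that the SDR does not use. The resulting square system has $B>0$. ∎

## 5 REGULAR SYSTEMS: APPROXIMATE ZEROS

Let $r=1$. A small residual gives an approximate zero only near a zero that is not too badly conditioned. For integer systems, most zeros have this property. The next lemma is a form of the arithmetic Bézout inequality (see Krick, Pardo and Sombra, 2001). We prove it in Section D.

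**Lemma 5.** *There is a universal constant $c$ with the following property. Let $f$ be regular and $\delta\in(0,1)$. Then all but at most $\delta B$ zeros $\zeta$ have a chart $\{x_a=1\}$ in which $|\zeta|\le1$ and $\|Df(\zeta)^{-1}\|\le2^{N^c/\delta}$.*

Since Algorithm 2 ends at a uniformly random zero, it usually avoids the exceptions.

**Theorem 4.** *There is a randomized algorithm that, given a regular homogeneous system $f$ and $\varepsilon,\delta_0\in(0,1)$, outputs an approximate zero within $\varepsilon$ of its associated zero $\zeta$. It never errs, and its expected running time is*
$$\big(N+\log(1/\varepsilon)+1/\delta_0\big)^{O(1)}.$$
*The law of $\zeta$ is within total variation distance $\delta_0$ of the uniform law on the $B$ zeros.*

*Proof.* Let $\delta=\delta_0/6$ and $M=N+\log_2(1/\varepsilon)+1/\delta$. Call the zeros provided by Lemma 5 *good*. Choose a moderate $K\ge2$ such that $\|Df(\zeta)^{-1}\|\le K/8$ at every good zero, in its chart, and $\|Df\|,\|D^2f\|\le K/2$ on $\{|y|\le3\}$ in every chart. Let $\rho=1/(2K^2)$.

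We *certify* a point $y$ in a chart if we can verify that
$$|y|\le2,\qquad\|Df(y)^{-1}\|\le K,\qquad|f(y)|\le\frac{\min(\varepsilon,\rho/4)}{2K}.$$
For the operator norm, we use a rational upper bound that is accurate within a factor $2$. By Lemma 1 at $y$, a certified point is an approximate zero within $\varepsilon$ of its associated zero. That zero is the only one within $\rho$ of $y$.

Conversely, there is a moderately small $\kappa\le\rho/100$ such that every point within $\kappa$ of a good zero $\zeta$, in the chart of $\zeta$, is certified there. If such a point is also certified in another chart, then $\zeta$ is within $\rho$ of it in that chart. So its associated zero is $\zeta$ in all cases.

Now take $\sigma$ moderately small. For every draw of $h$, Lemma 1 applied to $\tilde f=f+\sigma h$ at a good zero $\zeta$ gives a zero of $\tilde f$ within $\kappa/100$ of $\zeta$. Call it the *partner* of $\zeta$. Two good zeros with the same partner would be within $\kappa$ of each other in the chart of either one, so they are equal by Lemma 1(a).

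A trial runs Algorithm 2, allowing line 4 its expected-time bound multiplied by $1/\delta$. The ordering is deterministic, and line 3 is exact because it picks one factor of each $g_i$ independently. The trial refines its output to accuracy $\kappa/100$ and tries to certify it in each chart. We repeat trials until one succeeds.

On the event of Lemma 3, extend the partner map to a bijection from the zeros of $f$ to those of $\tilde f$. Let $\zeta^\ast$ be the zero of $f$ that corresponds to the end of the chosen path. Outside that event, let $\zeta^\ast$ be an independent uniform zero. By Proposition 1, $\zeta^\ast$ is uniform.

With probability at least $1-3\delta$, the event holds, the time limit is respected, and $\zeta^\ast$ is good. The trial then certifies a point with associated zero $\zeta^\ast$. Since $3\delta=\delta_0/2<1/2$, both claims follow. ∎

## 6 CONCLUSION

We bounded the cost of Bisect and Approximate on a solution curve by charging each rejected cell to a nearby point of a finite level set (Theorem 2). With a suitable order of the equations, each stage has weight $O(n)$ per path on average. This gives worst-case expected polynomial time for $\varepsilon$-solutions of all square multihomogeneous systems with $B>0$ (Theorem 3), and for approximate zeros of all regular homogeneous systems (Theorem 4).

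**Future Work.** Our analysis needs the starting zero to be random, and we do not know whether a deterministic algorithm can match these bounds. We have not optimized the exponents, and we claim no improvement over the best average-case bounds on Gaussian inputs. It would also be interesting to treat sparse systems with general Newton polytopes, where the mixed volume replaces $B$.

---

# Supplementary Material

## A CLASSICAL RESULTS USED IN THE PROOFS

We use Bertini's theorem, the adjunction formula and the Riemann–Hurwitz formula (Griffiths and Harris, 1978), together with the following facts.

**Fact 1** (Bézout; Morgan and Sommese, 1987; Fulton, 1998). On a product of projective spaces, a square system with degrees $v_1,\dots,v_n$ has at most $\langle v_1,\dots,v_n\rangle$ isolated zeros. It has exactly that many zeros if all its zeros are nondegenerate.

**Fact 2** (Schottky; Ahlfors, 1938). If $\varphi$ is holomorphic on the unit disc and omits $0$ and $1$, then
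$$\log|\varphi(u)|\le\frac{1+|u|}{1-|u|}\big(7+\log^+|\varphi(0)|\big).$$

The number $\langle v_1,\dots,v_n\rangle\prod_jn_j!$ is the permanent of the matrix $(v_{ij})$ with column $j$ repeated $n_j$ times. Results about permanents therefore apply to the bracket.

**Fact 3** (Alexandrov's inequality; van Lint, 1981). Let $v_3,\dots,v_n$ be nonnegative and $Q(u,v)=\langle u,v,v_3,\dots,v_n\rangle$. Then $Q(u,v)^2\ge Q(u,u)Q(v,v)$ for all nonnegative $v$ and all real $u$.

**Fact 4** (Jerrum, Sinclair and Vigoda, 2004). The permanent of a nonnegative integer matrix has a fully polynomial randomized approximation scheme. When the permanent is positive, one can also sample a permutation with probability proportional to its term, in polynomial time and up to any fixed total variation error.

**Fact 5** (Resultants; Jouanolou, 1991; Sombra, 2004). The resultant of forms $G_0,\dots,G_n$ in $n+1$ variables is an integer polynomial in their coefficients. It is homogeneous of degree $D_i=\prod_{l\ne i}\deg G_l$ in the coefficients of $G_i$. Its own coefficients have modulus at most $\prod_im_i^{D_i}$, where $m_i$ is the number of monomials of degree $\deg G_i$.

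If $f$ is regular, its zeros have representatives $\zeta_1,\dots,\zeta_B\in\mathbb C^{n+1}$ such that
$$|\mathrm{Res}(G,f_1,\dots,f_n)|=\prod_{q=1}^B|G(\zeta_q)|$$
for every form $G$ of positive degree. This is Poisson's formula.

## B MISSING PROOFS OF SECTION 3

*Proof of Lemma 1.* Let $A=DG(y_0)$. On $\mathcal B$ we have $\|I-A^{-1}DG\|\le K^2\rho=1/2$. So $y\mapsto y-A^{-1}(G(y)-w)$ is a $\frac12$-contraction, which gives (a).

If $|w-G(y_0)|\le\eta$, this contraction moves $y_0$ by at most $K\eta=\rho/2$. It therefore maps $\mathcal B$ into itself and has a unique fixed point. The inverse function theorem gives holomorphy, and (b) follows.

Under the assumptions of (c), the segment from $y$ to $\zeta$ lies in $\mathcal B$. Taylor's formula bounds the error after one step by $2K\cdot\frac K2|y-\zeta|^2$. Since $K^2|y-\zeta|\le1/8$, this bound can be iterated. ∎

*Cost of refinement.* By Lemma 1(c), a Newton step divides the error by at least $8$. To reach an accuracy $\xi'\le\rho/4$, perform $O(\log(1/\xi'))$ steps and round each iterate to a dyadic point within $\xi'/2$. All iterates stay within $\rho/4$ of the zero. The time is polynomial in $M+\log(1/\xi')$.

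*Cost of a cell.* Cells have length at least $2^{-\nu^\star}$. After line 2, the data $t_0$, $\ell$ and $y$ thus have bit length $M^{O(1)}$.

We compute the coefficients of $p$ exactly, one at a time. Each is found by substituting the current truncation into the formulas for $F$ and solving a linear system with matrix $J(y,t_0)$. It remains to check that these coefficients have polynomial bit length.

Multiply $F(y+w,t_0+s)-F(y,t_0)$ by a common denominator, of bit length $M^{O(1)}$. The result has the form $Aw+R(w,s)$ with Gaussian integer coefficients. Every monomial of $R$ is divisible by $s$ or has degree at least $2$ in $w$. Put $a=\det A\neq0$. The substitution $w=aw'$, $s=a^2s'$ turns the equation $Aw+R=0$ into
$$w'=-\operatorname{adj}(A)\,a^{-2}R(aw',a^2s'),$$
whose right side has Gaussian integer coefficients. So the coefficient of $s^k$ in $w(s)$ has denominator dividing $a^{2k-1}$. Its modulus is at most $\eta^{-k}$ by Lemma 1(b) and Cauchy's estimates. Its bit length is therefore $M^{O(1)}$ for $1\le k\le m$.

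Line 4 needs one more substitution into the formulas and a comparison of squared moduli.

## C MISSING PROOFS OF SECTION 4

### C.1 Proof of Lemma 2

For $r=1$ we have $B(k,l)=Bd_l/d_k$, which proves the last statement.

Let $Q$ be as in Fact 3 and let $a,b,c$ be nonnegative vectors. We use the inequality
$$Q(b,b)\,Q(a,c)\le2\,Q(a,b)\,Q(b,c). \tag{4}$$
It is known as Fenchel's inequality, or the reverse Khovanskii–Teissier inequality (see Lehmann and Xiao, 2017). We recall its proof.

We may assume $Q(b,b)>0$. Write $a=\alpha b+a'$ and $c=\gamma b+c'$, with $a'$ and $c'$ orthogonal to $b$ for $Q$. Then $\alpha,\gamma\ge0$. By Fact 3, the form $-Q$ is positive semidefinite on the orthogonal complement of $b$. From $Q(a,a)\ge0$ we get $-Q(a',a')\le\alpha^2Q(b,b)$, and similarly for $c'$. The Cauchy–Schwarz inequality gives $Q(a',c')\le\alpha\gamma Q(b,b)$. Hence $Q(a,c)\le2\alpha\gamma Q(b,b)$, which is (4).

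Write $k\prec l$ if $B(k,l)>2B$. We have $B(k,k)=B$, and Fact 3 gives $B(k,l)B(l,k)\le B^2$. So $\prec$ is irreflexive and asymmetric.

For distinct $k,l,q$, apply (4) with $(a,b,c)=(d_k,d_l,d_q)$, the fixed arguments of $Q$ being the $d_i$ with $i\ne k,l$. This gives
$$B(k,l)\,B(l,q)\le2B\cdot B(k,q),$$
so $\prec$ is transitive. Every nonempty set of equations therefore has a maximal element $k$, which satisfies $B(k,l)\le2B$ for all $l$ in the set.

By Fact 4, with probability at least $7/8$ we can estimate all ratios $B(k,l)/B$ within a factor $2$. Fill the positions from last to first. At each step, choose a remaining equation whose estimated ratios to all remaining equations are at most $4$. Such an equation exists, and its true ratios are at most $8$. ∎

### C.2 Proof of Lemma 3

We first treat one family of systems.

**Claim 1.** *Let $v_1,\dots,v_n$ have total degree at most $N$ and positive bracket. Let $T\subseteq[0,1]$ be a closed interval, and let*
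$$H_i(x,t)=\Phi_i(x,t)+a_i(t)h_i(x).$$
*Here the $h_i$ are independent random forms of degree $v_i$. The $\Phi_i$ are fixed forms of degree $v_i$, affine in $t$, with moderate coefficients. The $a_i$ are affine with slope in $[0,1]$, and satisfy $\alpha\le a_i\le1$ on $T$.*

*If $1/\alpha$ and $1/\beta$ are moderate, there are a moderate $\Lambda$ and $P_0=M^{O(1)}$, depending only on these bounds, with the following property. For every $P\ge P_0$, with probability at least $1-\beta$, all zeros of all systems $H(\cdot,t)$ with $t\in T$ are affine and satisfy $|z|\le\Lambda$ and $\|J^{-1}\|\le\Lambda$.*

*Proof.* We use a net argument twice. Let $G$ be a random $K$-Lipschitz map on a subset of $[-R,R]^q$, with $R,K\ge1$. Suppose that $\Pr[|G|\le u]\le Au^{q+1/2}$ at each point, for all $u\le1$. The subset has a $(u/K)$-net with at most $(3RK/u)^q$ points. Hence, for $u\le1/2$,
$$\Pr[\min|G|\le u]\le(6RK)^qA\sqrt{2u}. \tag{5}$$
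If $R,K,A$ are moderate and $q\le2n+1$, this is at most $\beta/2$ for a moderately small $u$.

We apply (5) to the coefficients before truncation. For $P$ above a threshold $M^{O(1)}$, truncation changes the maps $G$ below by at most $u/2$.

*Zeros stay away from infinity.* Normalize points of $X$ so that each $x_j$ has sup-norm $1$ and a coordinate equal to $1$. Put $\tau=(n+1)^{-(n+1)}$. By Lagrange interpolation, at most $n_j$ values $s\in\{0,\dots,n\}$ satisfy $|L_s(x_j)|<\tau$. So some $s$ has $|L_s(x_j)|\ge\tau$ for every $j$. Conditioning on all coefficients except the $c_s$ of each $h_i$, we obtain
$$\Pr[|H(x,t)|\le u]\le\big(\pi u^2\alpha^{-2}\tau^{-2N}\big)^n .$$
The normalized points that are not affine form at most $n2^n$ polydiscs of complex dimension $n-1$. Apply (5) to the product of each polydisc with $T$, with $q=2n-1$, and take a union bound. With probability at least $1-\beta/2$, we get $|H|\ge u_1$ at all these points, for a moderately small $u_1$.

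Let $K$ be a moderate Lipschitz bound for $H$ on the unit polydisc, with $K>u_1$. A normalized zero must have $|x_{j,0}|\ge u_1/K$ for all $j$. Otherwise, setting that coordinate to $0$ would contradict the last bound. So all zeros are affine and satisfy $|z|\le R:=K/u_1$.

*Zeros are well conditioned.* Consider $G=(H,\det J)$ on $\{|z|\le R\}\times T$. Since the bracket is positive, we can match each equation $i$ with its own affine variable, in a block $j$ with $v_{ij}\ge1$. Let $\gamma_i$ be the coefficient $c_{j,a}$ of that variable in the expression (3) for $h_i$.

At a fixed $(z,t)$, the determinant $\det J$ is affine in each $\gamma_i$. The coefficient of $\gamma_1\cdots\gamma_n$ in it is $\pm\prod_ia_i(t)$. For $\gamma$ uniform on the unit square and any $w\in\mathbb C$, we have $\mathbb E|\gamma-w|^{-3/2}\le4\pi+1<14$. Integrating over $\gamma_n,\dots,\gamma_1$ in turn gives
$$\mathbb E|\det J|^{-3/2}\le(14\alpha^{-3/2})^n .$$
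The coefficient $c$ of $h_i$ shifts $H_i$ by $a_i(t)c$ and does not appear in $J$. Markov's inequality therefore gives
$$\Pr[|G(z,t)|\le u]\le(14\alpha^{-3/2})^nu^{3/2}\cdot(\pi u^2\alpha^{-2})^n .$$
The exponent of $u$ is $2n+3/2$, so (5) applies with $q=2n+1$. With probability at least $1-\beta/2$, the number $1/|\det J|$ is then moderate at all zeros with $|z|\le R$. Cramer's rule bounds $\|J^{-1}\|$. ∎

We now prove Lemma 3. There are at most $(n+1)N^n$ tails, a moderate number. In each of the three steps below, a union bound over tails keeps the failure probability at most $\delta/3$.

*The systems $E^\pi$.* Apply Claim 1 to each admissible $E^\pi$. We take $a_i=\sigma$ for the equations $\tilde f_i$, and $a_i=1$, $\Phi_i=0$ for the linear equations. All zeros are then affine and nondegenerate, with a common moderate bound $\Lambda_0$. Fact 1 gives (a).

*Small values of $t$.* Let $(\lambda,\pi)$ be an admissible $(k-1)$-tail, and let $\lambda'$ be another factor of $g_k$. The form $\lambda'$ is independent of $E^{(\lambda,\pi)}$, and its coefficient $c$ is uniform on a grid of mesh $2^{-P}$. If $2^{-P}\le u$, then at each of the at most $B$ isolated affine zeros of that system, $\Pr[|\lambda'|\le u]\le9u^2$. For a moderately small $u$, we may therefore assume that all these values exceed $u$.

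The zero sets of the admissible $E^{(\lambda,\pi)}$ are then disjoint. Together they give $B_\pi$ zeros of $F^\pi(\cdot,0)$. At such a zero, the Jacobian of $F^\pi(\cdot,0)$ is that of $E^{(\lambda,\pi)}$ with row $k$ multiplied by the other factors of $g_k$. Their product has modulus at least $u^N$, so the inverse Jacobian is moderate.

Apply Lemma 1 to $(z,t)\mapsto(F^\pi(z,t),t)$ at these points. They continue to $B_\pi$ disjoint paths on $[0,t_\ast]$, for a moderately small $t_\ast$, with moderate bounds on $|z|$ and $\|J^{-1}\|$.

*The remaining values of $t$.* Condition on $g_k$. Apply Claim 1 to $F^\pi$ on $T=[t_\ast,1]$, with $a_k(t)=\sigma t$ and $\alpha=\sigma t_\ast$. For $t\in T$, all zeros are nondegenerate and obey a moderate bound. By Fact 1 and the implicit function theorem, they form exactly $B_\pi$ paths. At $t_\ast$ these must join the paths already constructed, which proves (b).

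The constants $\Lambda_0$, $u$, $t_\ast$ and $\Lambda$ are chosen once, in this order, and depend neither on $k$ nor on $P$. We choose $P$ last. ∎

### C.3 Proof of Lemma 4

Fix $k$. For a $k$-tail $\pi$, let $v_1,\dots,v_n$ be the degrees of the equations of $E^\pi$. Write $[u]_\pi$ for the bracket $\langle v_1,\dots,v_n\rangle$ with $v_k$ replaced by $u$. Then $[d_k]_\pi=B_\pi$. Summing over all $k$-tails, multilinearity and (2) give
$$\sum_\pi[d_l]_\pi=B(k,l)\le8B\qquad(l\le k). \tag{6}$$
All terms are nonnegative. Now let $\pi$ be admissible, and let $C$ be the Riemann surface of the paths of $F^\pi$. At all but finitely many points of $C$, the point $(z,t)$ is finite and $J$ is invertible. Near such a point, $C$ coincides with $\{F^\pi=0\}$.

*Marked points.* Let $z_a$ be a variable in block $j$. Suppose first that $d_{lj}=0$ for all $l\le k$. Then block $j$ occurs only in the linear equations, which involve neither $t$ nor other blocks. Since the zeros on the paths are isolated, these equations determine $z_a$, and $z_a$ is constant.

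Otherwise, fix $l\le k$ with $d_{lj}\ge1$. For generic $w$, the points of $C$ where $z_a=w$ are distinct isolated zeros of the system $(F^\pi,z_a-w)$. Their number is the total degree of $z_a$ on $C$. Only equation $k$ depends on $t$, and it has degree one in $t$. Fact 1 on $X\times\mathbb P^1$ therefore bounds this number by $[e_j]_\pi\le[d_l]_\pi$.

So $z_a$ accounts for at most $3[d_l]_\pi$ marked points. By (6), the number of marked points over all variables and tails is at most $24nB$.

*Ramification.* We claim that
$$\sum_{\mathfrak p\in C}b(\mathfrak p)\le\sum_{l<k}[d_l]_\pi+2B_\pi. \tag{7}$$
The curve $\{F^\pi=0\}$ may be singular, so we compare it with a generic one.

The map $t:C\to\mathbb P^1$ has degree at least $B_\pi$ because of the paths, and at most $B_\pi$ by Fact 1. Surround its branch values by disjoint closed discs, each containing one branch value. Choose them so that, over their boundary circles, all points of $C$ are finite and have invertible $J$. If the preimage of the boundary of a disc $D$ consists of $c_D$ circles, then
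$$\sum_{t(\mathfrak p)\in D}b(\mathfrak p)=B_\pi-c_D .$$

Replace the $n-1$ equations other than the $k$-th, and the two forms $\tilde f_k$ and $g_k$, by nearby generic forms of the same degrees. Call the last two $f'$ and $g'$. The forms of a given degree have no common zero on $X$. By Bertini's theorem, the $n-1$ equations now cut out transversally a smooth curve $Y\subseteq X$, possibly disconnected, on which $f'$ and $g'$ have no common zero.

The perturbed homotopy has solution curve $Y$, with parameter $t'=g'/(g'-f')$. Let $Y_1$ be the union of the components on which $t'$ is not constant. The map $t':Y_1\to\mathbb P^1$ has degree $B_\pi$.

The $B_\pi$ nondegenerate zeros over each circle $\partial D$ persist under a small perturbation. They lie on $Y_1$ because they are isolated, and so they fill the fibers of $t'|_{Y_1}$. The preimage of $D$ in $Y_1$ is thus a surface with $c_D$ boundary circles. Each of its components has nonempty boundary, so its Euler characteristic is at most $c_D$. By the Riemann–Hurwitz formula, $t'$ has total ramification at least $B_\pi-c_D$ over $D$. Hence the left side of (7) is at most the total ramification of $t'$ on $Y_1$.

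The canonical bundle of $X$ has degree $-\sum_j(n_j+1)e_j$. By adjunction and the Riemann–Hurwitz formula, the ramification of $t'$ on a component of $Y_1$ is the intersection number of that component with the class
$$-\sum_j(n_j+1)e_j+\sum_{i>k}v_i+\sum_{l<k}d_l+2d_k .$$
An admissible tail has at most $n_j$ forms in block $j$. So this vector is at most $\sum_{l<k}d_l+2d_k$ in each coordinate. Each class $e_j$ has nonnegative intersection with every curve, and the intersection number of a class $u$ with $Y$ is $[u]_\pi$. Summing over components proves (7).

By (6) and (7), the ramification over all tails is at most $(8(k-1)+2)B\le8nB$. Therefore
$$\sum_\pi W_\pi\le2\cdot8nB+24nB=40nB. \qquad ∎$$

## D MISSING PROOFS OF SECTION 5

*Proof of Lemma 5.* Let $\Psi(x)\in\mathbb C^{n+1}$ be the vector of signed maximal minors of the $n\times(n+1)$ Jacobian matrix of $f$. Its entries are forms of degree $D=\sum_i(d_i-1)$ with Gaussian integer coefficients.

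At a zero $\zeta$, the vector $\Psi(\zeta)$ is nonzero and spans the kernel of that matrix. By Euler's identity the kernel contains $\zeta$, so $\Psi(\zeta)$ is proportional to $\zeta$. Let $\hat\zeta$ be a representative with $\hat\zeta_a=1=|\hat\zeta|$. In the chart $\{x_a=1\}$, we then have
$$|\det Df(\zeta)|=|\Psi_a(\hat\zeta)|=|\Psi(\hat\zeta)|.$$

We claim that
$$\prod_{q=1}^B|\Psi(\hat\zeta_q)|\ge2^{-BN^{O(1)}}. \tag{8}$$
If $D=0$, then $\Psi$ is a nonzero Gaussian integer vector and (8) is clear. Otherwise, take the representatives $\zeta_q$ of Fact 5 and define, for $u\in\mathbb C^{n+1}$,
$$R_1(u)=\mathrm{Res}(u\cdot x,f),\qquad R_2(u)=\mathrm{Res}(u\cdot\Psi,f).$$
Their moduli are $\prod_q|u\cdot\zeta_q|$ and $\prod_q|u\cdot\Psi(\zeta_q)|$. Let $\mathbb T$ be the torus on which all $|u_a|=1$.

The polynomial $R_2$ is nonzero and has Gaussian integer coefficients. So $\max_{\mathbb T}|R_2|\ge1$, which gives
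$$\prod_q|\Psi(\zeta_q)|\ge(n+1)^{-B}.$$

Let $\|f_i\|_1$ be the sum of the moduli of the coefficients of $f_i$. The coefficient bound in Fact 5 gives
$$\max_{\mathbb T}|R_1|\le(n+1)^{2B}\prod_i\big((n+1)^{d_i}\|f_i\|_1\big)^{B/d_i}\le2^{BN^{O(1)}}.$$
By Jensen's formula, the mean of $\log|u\cdot\zeta_q|$ over $\mathbb T$ is at least $\log|\zeta_q|$. Therefore $\prod_q|\zeta_q|\le2^{BN^{O(1)}}$. Since $|\Psi(\hat\zeta_q)|=|\Psi(\zeta_q)|/|\zeta_q|^D$, this proves (8).

Finally, choose $A=2^{N^{O(1)}}\ge1$ with $|\Psi|\le A$ on the unit ball. The numbers $\log_2(A/|\Psi(\hat\zeta_q)|)$ are nonnegative, and by (8) their mean is $N^{O(1)}$. By Markov's inequality, all but at most $\delta B$ of them are at most $N^{O(1)}/\delta$. At the corresponding zeros we have $|\det Df|\ge2^{-N^{O(1)}/\delta}$, and Cramer's rule gives the bound on $\|Df^{-1}\|$. ∎
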